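\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\II}{{\mathrm{II}}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\Tan}{\operatorname{Tan}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Complete Intersection Theorem For Fano Manifolds Of High Index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a smooth complex projective variety of dimension $n$ with
$-K_X=\cO_X(r)$ and $r\ge (2n+5)/3$ is a complete intersection.
This bound was proposed by Ionescu and Russo, and the constant $5$ cannot
be lowered. Their version of the Hartshorne conjecture for the variety of
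lines through a general point follows.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}

Hartshorne's conjecture \cite{Ha} predicts that a smooth subvariety of
projective space is a complete intersection as soon as its dimension is more
than twice its codimension. It is open even for Fano manifolds. For those
there is a parallel expectation, in which small codimension is replaced by a
condition on the canonical class: an embedded Fano manifold whose index is
large compared with its dimension should be a complete intersection.

Ionescu and Russo \cite[Proposition 3.6]{IR} proposed the precise bound
$(2n+5)/3$ for the index. They showed that it would follow from two
conjectures taken together: Hartshorne's conjecture for Fano manifolds, and
Hartshorne's conjecture for the variety of lines through a general point.
They proved it for manifolds cut out by quadrics \cite[Theorem 3.8]{IR}.
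It is also known when the index is at least $n-2$, from the classifications
in \cite{KO, Fu, Mu}, and in codimension two \cite{BC}.
In this paper we prove it in general, with no assumption on the
codimension, the degree or the equations.

\begin{theorem}\label{thmmain}
Let $X\subset\PP^N$ be a smooth connected complex projective variety of
dimension $n$ with $-K_X=\cO_X(r)$. If
\[ r\ge \frac{2n+5}{3}, \]
then $X$ is a complete intersection.
\end{theorem}

The second of the two conjectures just mentioned, called (HCL) in
\cite[Conjecture 3.3]{IR}, is a consequence.

\begin{corollary}\label{corhcl}
Let $X\subset \PP^N$ be a projective manifold of dimension $n$, covered by
the lines of an irreducible component of its Hilbert scheme of lines. Let
$F\subset\PP^{n-1}$ be the variety of those lines of the component which pass
through a general point, and suppose $\dim F\ge (n-1)/2$. If $\dim F$ is more
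than twice the codimension of $F$ in its linear span, then $F$ is a complete
intersection.
\end{corollary}

\bigskip

{\it Remarks:}
1. The theorem fails for $r=(2n+4)/3$, as the spinor tenfold and the Cayley
plane show (section \ref{examples}).

2. Put $k=n+1-r$. The hypothesis reads $n\ge 3k+2$. In this range the
theorem classifies the embedded Fano manifolds of every coindex $k$: there is
one family for each partition $k=\sum (d_j-1)$.

3. The closest recent work is that of Fedorov \cite{Fe}, who proves that
$\deg X\le n-1$ forces $X$ to be a complete intersection or the Grassmannian
$Gr(2,5)$. He factors the Chern polynomial of the normal bundle, using
extremal rays of its flag bundle, and then applies Riemann--Roch. Our sections
\ref{secid} and \ref{secsplit} have the same outline, with different
arguments. The varieties of theorem \ref{thmmain} can have degree as large as
$2^k$, and most of our work goes into bounding their codimension.

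\smallskip

{\it Notation:}
$X$ is always as in theorem \ref{thmmain}, $H$ is its hyperplane class,
$c=N-n$, and
\[ E:=\cN_{X/\PP^N}(-1). \]
This bundle has rank $c$, is a quotient of $\cO_X^{N+1}$, and has determinant
$\cO_X(k)$. If $k=0$, then $E$ is trivial and $X$ is linear. So we assume
\[ k\ge 1,\qquad n\ge 3k+2,\qquad r\ge 2k+3. \]
We write $\PP(V)$ for the space of lines in $V$, and $\Sec Y$, $\Tan Y$ for
the secant variety and the union of the embedded tangent spaces of $Y$.
Cohomology has rational coefficients. A class on a projective variety is
{\it ambient} if it is a polynomial in the hyperplane class.
The $2$-adic valuation is $v_2$, and $\theta=s\frac{d}{ds}$.

\smallskip

{\it Structure of the paper:}
Section \ref{setup} collects the known results that we use and explains the
plan. Section \ref{secid} compares the normal bundle of $X$ with that of its
variety of lines. Section \ref{secsplit} proves the theorem when $c\le k$.
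Sections \ref{secquad} and \ref{secadic} derive constraints from the
assumption $c>k$, and section \ref{secode} shows that they are incompatible.
Section \ref{examples} discusses the extremal examples.

\section{Lines through a general point}\label{setup}

\subsection{Known results}
Let $Y\subset \PP^M$ be a smooth connected variety of dimension $y\ge 1$.

\begin{enumerate}
\item[(a)] (Barth, Larsen \cite{Ba, La}.) $H^i(Y)$ is ambient for
$i\le 2y-M$, and $\pi_i(\PP^M,Y)=0$ for $i\le 2y-M+1$.

\item[(b)] (Fulton--Hansen \cite{FH}.) Either $\Tan Y=\Sec Y$, or these
varieties have dimensions $2y$ and $2y+1$.

\item[(c)] (Zak \cite{Za}.) Let $Y$ be nondegenerate. The locus along which a
hyperplane is tangent to $Y$ has dimension at most $M-y-1$. If $3y>2(M-2)$,
then $\Sec Y=\PP^M$.

\item[(d)] (Sato \cite{Sa}.) If $Y$ is covered by linear spaces of dimension
greater than $y/2$, then $Y$ is a projective bundle with linear fibers of
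positive dimension. In particular $Y$ is linear if moreover $b_2(Y)=1$.

\item[(e)] (Le Potier's vanishing theorem, in the form
\cite[Theorem A]{Ma}.) If $G$ is a nef bundle of rank $\varrho$ on $Y$ and $A$
is an ample line bundle, then $H^i(K_Y\otimes\bigwedge^aG\otimes A)=0$ for
$i>\varrho-a$.

\item[(f)] (Hironaka--Matsumura \cite{HM}.) Every formal-rational function on
the completion of $\PP^M$ along $Y$ is a rational function on $\PP^M$.
\end{enumerate}

\subsection{The variety of lines}
Since $r\ge (n+3)/2$, the Picard group of $X$ is $\ZZ H$ \cite{Wi} and $X$ is
covered by lines \cite{Mo}. Let $x\in X$ be a general point and $V=T_xX$.
The lines of $X$ through $x$ form a smooth irreducible nondegenerate variety
\[ F\subset \PP(V)=\PP^{n-1} \]
of dimension $r-2$; see \cite[Theorem 2.5]{Hw} and \cite[Theorem 2.2]{IR}.
Thus $F$ has codimension $k$ and dimension
\[ p:=n-1-k\ge 2k+1. \]
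Let $h$ be its hyperplane class and
\[ W:=\cN_{F/\PP(V)}(-1). \]
The fiber of $W$ at $\ell\in F$ is $V/\widehat T_\ell$, where
$\widehat T_\ell$ is the affine tangent space of $F$.

By (b) and (c), $\Tan F=\Sec F=\PP(V)$. So a general $u\in V$ defines a
section of $W$ whose zero locus is nonempty. As $V$ generates $W$, this locus
has codimension $k$. Hence
\begin{equation}\label{top}
\int_F c_k(W)h^{p-k}>0 .
\end{equation}

\subsection{The second fundamental form}
Let $\II:S^2V\to \cN_{X/\PP^N,x}$ be the second fundamental form. We use the
same letter for a point of $\PP(V)$ and for a vector representing it. Then
$\II(\ell,\ell)=0$ for $\ell\in F$. Let $c_0$ be the rank of $\II(u,\cdot)$
for general $u\in V$. A classical formula of Terracini gives
$\dim\Tan X=n+c_0$ (see \cite[section 1]{IR}).

\begin{lemma}\label{lemmac}
$c_0<2k$.
\end{lemma}

\begin{proof}
Let $u$ be general. Then $u\notin F$, and $\II(u,u)\ne 0$ because $X$ is not
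linear. The points of $F$ which lie on a secant line through $u$ form a set of
dimension $2p+1-(n-1)=p-k+1$. If $u=\ell_1+\ell_2$ with $\ell_i\in F$, then
$\II(u,\ell_1)=\frac12\II(u,u)$. So this set lies in
\[ \PP\{v\ |\ \II(u,v)\in\CC\cdot\II(u,u)\}, \]
a linear space of dimension $p+k-c_0+1$. The linear space contains $u$, so it
is not contained in $F$. Therefore $p-k+1<p+k-c_0+1$.
\end{proof}

In particular $c_0<n$, and $\Tan X=\Sec X$ by (b). A general projection embeds
$X$ in $\PP^{n+c_0}$. If the image is a complete intersection, then it is
linearly normal, so it is projectively equivalent to $X$ inside the span of
$X$. It is therefore enough to treat the image. {\it From now on we assume
that $\Tan X=\PP^N$.} Then $X$ is nondegenerate and $c=c_0<2k$.

The dual of $\II$ identifies $\cN^*_{X/\PP^N,x}$ with a $c$-dimensional space
$A$ of symmetric bilinear forms on $V$. The corresponding quadrics contain
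$F$, and
\begin{equation}\label{polar}
\text{for general $u\in V$, no nonzero $q\in A$ has } q(u,\cdot)=0 .
\end{equation}

\subsection{The idea of the proof of theorem \ref{thmmain}}
The bundles $E$ and $W$ satisfy a difference relation in the $K$-group of $F$.
When $c\le k$, all their Chern classes are ambient and the relation becomes a
difference equation for polynomials. It forces the Chern roots of $E$ to be
integers. Riemann--Roch then supplies enough sections to split $E$.

When $\sigma:=c-k$ is positive, $F$ lies on more quadrics than its
codimension, so some of them are singular at points of $F$. We use these
quadrics as follows.
\begin{enumerate}
\item A product of three Euler classes vanishes. As a result, certain products
of generating series of the Chern classes of $W$ and $W(-1)$ agree, to high
order, with polynomials of degree at most $\sigma-3$.
\item The same vanishing, read in topological $K$-theory, shows that $k$ is
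exponentially large in $\sigma$.
\item By (1), two different weightings of the Chern classes of $W(-1)$ satisfy
first order differential equations of small degree. A resultant shows that
this requires $k$ to be at most quadratic in $\sigma$.
\end{enumerate}
The two estimates leave only the pair $(k,\sigma)=(16,8)$, which is removed by
induction on $k$.

\section{The difference relation}\label{secid}

Let $\pi:\mathcal U\to F$ be the family of lines through $x$ and
$ev:\mathcal U\to X$ the evaluation map. Fix a hyperplane not containing $x$.
Let $S_0$ and $S_\infty$ be the sections of $\pi$ which $ev$ sends to $x$ and
into the hyperplane, respectively. The second one gives an embedding
$\iota:F\to X$ with $\iota^*\cO_X(1)=\cO_F(1)$. We have
\[ \cO(S_\infty)=ev^*\cO_X(1)=\cO(S_0)\otimes\pi^*\cO_F(1). \]

\begin{lemma}\label{lemmadiff} {\bf Difference Lemma}

1) In the $K$-group of $F$,
\[ [\iota^*E]+[W(-1)]=[\cO_F^c]+[W]. \]

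2) Let $i\le k$. If $c_1(E),\dots,c_{i+1}(E)$ are ambient, then so are
$c_1(W),\dots,c_i(W)$.
\end{lemma}

\begin{proof}
Every line $\ell$ through the general point $x$ is free. Hence the sequence
\[ 0\to H^0(\cN_{\ell/X}(-x))\to H^0(\cN_{\ell/\PP^N}(-x))\to
H^0(\cN_{X/\PP^N}|_\ell(-x))\to 0 \]
is exact. So the normal bundle of $F$ in the space $\PP^{N-1}$ of all lines
through $x$ is
\[ \pi_*\bigl(ev^*\cN_{X/\PP^N}(-S_0)\bigr)=(\pi_*ev^*E)(1). \]
Since $\PP(V)\subset\PP^{N-1}$ is linear of codimension $c$, we get
$[\pi_*ev^*E]=[W]+[\cO_F^c]$. As $E$ is globally generated, restriction to
$S_0$ and to $S_\infty$ gives surjections from $\pi_*ev^*E$ onto $\cO_F^c$ and
onto $\iota^*E$. The first kernel has class $[W]$, and the second kernel is the
first one twisted by $\cO_F(-1)$. This proves 1).

Taking Chern characters, we find
\begin{equation}\label{chW}
(1-e^{-h})\ch W=\iota^*\ch E-c .
\end{equation}
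By the hard Lefschetz theorem, multiplication by $h$ is injective on
$H^{2i}(F)$ for $i\le k$, since $2k<p$. Now 2) follows by induction on $i$.
\end{proof}

Formula (\ref{chW}) is a form of the known Riemann--Roch computation on a
minimal family of rational curves \cite{AC}. Identity (\ref{gamma}) below is of
the kind satisfied by the hypergeometric Euler classes of a split bundle in
mirror theorems \cite{Gi, LLY}, \cite[section 6]{Ki}. Here it is used in the
opposite direction, to detect a splitting.

\begin{lemma}\label{lemmaint} {\bf Integrality Lemma}

If $c\le k$, then the total Chern class of $E$ is $\prod_{j=1}^c(1+e_jH)$ for
some integers $0\le e_1\le\dots\le e_c$ with sum $k$.
\end{lemma}

\begin{proof}
Since $n-c\ge 2c$, all Chern classes of $E$ are ambient by (a). By lemma
\ref{lemmadiff} so are those of $W$. Write the total Chern classes as
$\prod_{j=1}^c(1+e_jH)$ and $\prod_{i=1}^k(1+b_ih)$ with $e_j,b_i\in\CC$. As
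$c+k<p$, we have $h^{c+k}\neq0$, and lemma \ref{lemmadiff} gives the identity of
polynomials
\begin{equation}\label{gamma}
\prod_j(z+e_j)\prod_i(z+b_i-1)=z^c\prod_i(z+b_i).
\end{equation}
So the multisets $\{e_j\}\cup\{b_i-1\}$ and $\{0,\dots,0\}\cup\{b_i\}$ agree.
Counting the nonintegers in both, we see that every $e_j$ is an integer.
Counting the negative integers, we get
$\#\{j\ |\ e_j<0\}+\#\{i\ |\ b_i=0\}=0$.
\end{proof}

\section{The splitting of the normal bundle}\label{secsplit}

\begin{theorem}\label{thmsplit}
If $c\le k$, then $X$ is a complete intersection.
\end{theorem}

The use of an extremal summand on lines in the proof goes back to Barth and
Van de Ven \cite{BV}. The passage from a split normal bundle to a complete
intersection is a special case of a criterion of Faltings \cite{Fa}.

\subsection{The filtration}
By Kodaira vanishing, $\cO_X(t)$ has no higher cohomology for $t>-r$, and
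$H^1(\cO_X(t))=0$ for all $t$. Since
$E^*(t)=K_X\otimes\bigwedge^{c-1}E\otimes\cO_X(t+r-k)$, statement (e) gives
\begin{equation}\label{van}
H^i(E^*(t))=0\qquad\text{for } i\ge 2,\ t\ge 0 .
\end{equation}

We construct, for $a=0,\dots,c$, a quotient bundle $G$ of $E^*$ of rank
$\varrho=c-a$ with two properties:
\begin{itemize}
\item the kernel of $E^*\to G$ has a filtration with quotients
$\cO_X(-e_1),\dots,\cO_X(-e_a)$;
\item $G^*$ is nef on every line through a general point of $X$.
\end{itemize}
For $a=0$ take $G=E^*$. Suppose that $G$ is given for some $a<c$, and put
$e=e_{a+1}$. Then (\ref{van}) also holds for $G$, and
$\ch G=\sum_{j>a}\exp(-e_jH)$. Hence
\[ h^0(G(e))\ge\chi(G(e))=\sum_{j>a}\chi(\cO_X(e-e_j))
=\#\{j>a\ |\ e_j=e\}>0. \]
Choose a nonzero section $\varphi$ of $G(e)$.

\smallskip

{\it Claim:} For general $x$ and every $\ell\in F$, all summands of
$G(e)|_\ell$ have degree at most $0$.

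{\it Proof:} Let $\mu\ge0$ be the least degree of a summand of $G^*|_\ell$, the
minimum being taken over all $\ell\in F$. Then $G(\mu)|_\ell$ never has a
positive summand, and it has a trivial summand for some $\ell=\ell_0$. The
sheaf
\[ \mathcal R=R^1\pi_*\bigl(ev^*(G(\mu))(-S_0)\bigr) \]
is locally free of rank $\sum_{j>a}(e_j-\mu)\le k$, and its formation commutes
with base change. Let $v\ne0$ be the value at $x$ of a nonzero section of
$G(\mu)|_{\ell_0}$. The connecting map $G(\mu)_x\otimes\cO_F\to\mathcal R$
sends $v$ to a section vanishing at $\ell_0$. A reduced irreducible component
$Z$ of its zero locus has dimension at least $p-k>\varrho$.

Over $Z$ the vector $v$ extends to a section of $ev^*(G(\mu))$ on
$\pi^{-1}(Z)$. This section has no zeros, because on each line it is a nonzero
section of a bundle without positive summands. Restricting it to $S_\infty$, we
find that the top Chern class $\prod_{j>a}(\mu-e_j)h^\varrho$ vanishes on $Z$.
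So $\mu=e_j$ for some $j>a$, and $\mu\ge e$. This proves the claim.

\smallskip

Take $x$ general, so that in particular $\varphi(x)\ne0$. By the claim,
$\varphi$ has no zero on the cone $ev(\mathcal U)$, which has dimension $n-k$.
If $\varphi$ had zeros in $X$, they would form a set of dimension at least
$n-c$. This set would meet the cone in $\PP^N$, since $(n-k)+(n-c)\ge n+c$.
Thus $\varphi$ defines a subbundle $\cO_X(-e)\subset G$. By the claim it is a
direct summand on each line through a general point. So $G/\cO_X(-e)$ has the
two properties for $a+1$.

\subsection{Proof of theorem \ref{thmsplit}}
For $a=c$ we obtain a filtration of $E^*$ with quotients $\cO_X(-e_j)$. It
splits because $H^1(\cO_X(t))=0$ for all $t$. If $\mathcal I$ is the ideal
sheaf of $X$, this says
\[ \mathcal I/\mathcal I^2=\bigoplus_j\cO_X(-d_j),\qquad d_j=e_j+1. \]
Consequently $H^1((\mathcal I^a/\mathcal I^{a+1})(t))=0$ for all $a$ and $t$,
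and the generator of the $j$-th summand lifts to a formal section $f_j$ of
$\mathcal I(d_j)$ along $X$. By (f), $f_j$ is a rational section of
$\cO_{\PP^N}(d_j)$. Its polar divisor does not meet $X$, so it is empty, and
$f_j$ is a form of degree $d_j$.

The scheme $f_1=\dots=f_c=0$ coincides with $X$ in a neighborhood of $X$. It is
connected, being defined by fewer than $N$ equations. So it equals $X$. \qed

\section{The singular quadrics}\label{secquad}

In this section and the next two we suppose that
\[ \sigma:=c-k>0 . \]
By lemma \ref{lemmac}, $\sigma<k$. Put
\[ g:=k-\sigma,\qquad m:=k-\lceil\sigma/2\rceil=g+\lfloor\sigma/2\rfloor,
\qquad \tau:=\sigma-3 . \]
Then
\begin{equation}\label{range}
n-c\ge 2k+2-\sigma\ge 2(m+1).
\end{equation}
By (a), the Chern classes of $E$ are ambient up to degree $m+1$. By lemma
\ref{lemmadiff} we may write
\[ c_a(W)=w_ah^a,\qquad c_a(W(-1))=t_ah^a\qquad(0\le a\le m) \]
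with $w_a,t_a\in\QQ$.

Let $q\in A$. Differentiating $q(\ell,\ell)=0$ once and twice along arcs in the
affine cone over $F$, we obtain, for $\ell\in F$,
\begin{equation}\label{isotropic}
q(\ell,\widehat T_\ell)=0,\qquad\text{and}\qquad
q(\ell,\cdot)=0\ \Rightarrow\ q(\widehat T_\ell,\widehat T_\ell)=0 .
\end{equation}
In particular $q(\ell,\cdot)$ is an element of $W_\ell^*$.

\subsection{The ranks}
The following estimate is in the spirit of Landsberg's rank restrictions
\cite{Lan}.

\begin{lemma}\label{lemmarank} {\bf Rank Lemma}

Let $B\subset\PP(A)$ be an irreducible subvariety of codimension $\epsilon$
whose general member has rank $\rho$. Then $\rho+\epsilon\ge n-c+1$.
\end{lemma}

\begin{proof}
We may enlarge $B$ to the closure of a component of the locus of rank $\rho$.
Let $\mathcal C$ be the conormal variety, consisting of the pairs of a point of
$X$ and a hyperplane tangent there. Its fiber over $x$ is $\PP(A)$. Let $\psi$
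be the map from $\mathcal C$ to the dual projective space. The kernel of
$d\psi$ at a point is the kernel of the corresponding quadratic form.

As $x$ is general, $B$ is a component of a general fiber of an irreducible
subvariety $\mathcal B\subset\mathcal C$ of codimension $\epsilon$ on which the
generic rank is $\rho$. At a general point of $\mathcal B$ the kernel of
$d(\psi|_{\mathcal B})$ has dimension at least $n-\rho-\epsilon$. By generic
smoothness this is the dimension of a fiber of $\psi|_{\mathcal B}$, which is
at most $c-1$ by (c).
\end{proof}

\begin{lemma}\label{lemmafour}
$\sigma\ge4$.
\end{lemma}

\begin{proof}
The set of $(\ell,q)\in F\times\PP(A)$ with $q(\ell,\cdot)=0$ is the zero locus
of a section of a bundle of rank $k$. It maps onto $F$ because $c>k$. Take a
component which maps onto $F$, and let $B$ be its image in $\PP(A)$, with
$\epsilon$ and $\rho$ as above. The fiber over a general $q\in B$ has dimension
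at least $p-k+\epsilon\ge k+1+\epsilon$. It lies in $\PP(\ker q)$, which has
dimension
\[ n-\rho-1\le c-2+\epsilon=k+\sigma-2+\epsilon . \]
Hence $\sigma\ge3$. If $\sigma=3$, the fiber is all of $\PP(\ker q)$, so $F$ is
covered by linear spaces of dimension at least $p-k>p/2$. But $b_2(F)=1$ by
(a). Then $F$ is linear by (d), although it is nondegenerate of positive
codimension.
\end{proof}

\subsection{The three Euler classes}
For a class $\eta$ of degree one, write $W\langle\eta\rangle$ for the twist of
$W$ by a line bundle with first Chern class $\eta$. In the next statement
$\eta$ is an indeterminate.

\begin{lemma}\label{lemmavan} {\bf Vanishing Lemma}

Let $g<d\le m$ and $\nu=\max(1,d-\tau)$. Then the polynomial
\[ \Gamma_d:=c_d\bigl(W(-1)\oplus W\langle-\eta\rangle\bigr)\in\QQ[h,\eta] \]
is divisible by $\eta^\nu$.
\end{lemma}

\begin{proof}
Put $c'=2k+1-d\le c$, and let $A'\subset A$ be a general subspace of dimension
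$c'$. Consider the closed set
\[ K=\bigcup_{q\in\PP(A')}\PP(\ker q)\subset\PP(V). \]
A component of codimension $\epsilon$ of the locus of rank $\rho$ in $\PP(A)$
contributes to $K$ a set of dimension at most $(c'-1-\epsilon)+(n-\rho-1)$. By
lemma \ref{lemmarank} and (\ref{range}), the codimension of $K$ is at least
\[ n-c-c'+2\ge 2k+4-\sigma-c'=d-\tau . \]
It is also at least $1$, by (\ref{polar}). So there is a subspace $U\subset V$
of dimension $\nu$ such that $q(u,\cdot)\ne0$ for all nonzero $q\in A'$ and
$u\in U$.

We work on $F\times\PP(A')\times\PP(U)$, with points $(\ell,q,u)$ and
hyperplane classes $h,\xi,\eta$. The image of $u$ in $V/\widehat T_\ell$ is a
section of $W\langle\eta\rangle$, and $q(\ell,\cdot)$ is a section of
$W^*\langle h+\xi\rangle$. The product of the Euler classes of these two
bundles is represented by a cycle on the common zero locus $\Xi$ of the
sections. At a point of $\Xi$ we have $u\in\widehat T_\ell$ and
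$q(\ell,\cdot)=0$. By (\ref{isotropic}), the nonzero linear form $q(u,\cdot)$
then annihilates $\widehat T_\ell$. So $W^*\langle\eta+\xi\rangle$ has a
nowhere vanishing section on the reduced scheme $\Xi$, and the product of the
three Euler classes is zero. With $P(z)=\sum_a c_a(W)z^{k-a}$, this reads
\[ P(\eta)\,P(-\xi-h)\,P(-\xi-\eta)=0 . \]
The coefficient of $\xi^{c'-1}$ gives
\[ P(\eta)\,\Gamma_d=0\quad\text{in } H^*(F)[\eta]/(\eta^\nu). \]

Suppose that the lowest nonzero term of $\Gamma_d$ in $\eta$ is
$\gamma h^{d-i}\eta^i$ with $i<\nu$. Then $\gamma\,c_k(W)h^{d-i}=0$. Since
$d\le k<p-k$, this contradicts (\ref{top}).
\end{proof}

\subsection{The generating series}
Define
\[ \Phi(s):=\sum_{b=0}^m\frac{(\sigma-1)!}{(\sigma-1+b)!}\,t_bs^b,\qquad
\Psi(s):=\sum_{a=0}^m\frac{(k-a)!}{k!}\,w_as^a . \]
The formula $t_l=\sum_a(-1)^{l-a}\binom{k-a}{l-a}w_a$ for the Chern classes of
a twist is equivalent to
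\begin{equation}\label{twist}
e^{-s}\Psi(s)\equiv\sum_{l=0}^m\frac{(k-l)!}{k!}\,t_ls^l \pmod{s^{m+1}} .
\end{equation}
Let $\Delta_j(z)=\prod_{i=1}^j(z+\sigma-i)$, a monic polynomial of degree $j$.

\begin{lemma}\label{lemmapoly} {\bf Polynomiality Lemma}

For $0\le j<\lfloor\sigma/2\rfloor$ and $\tau<l\le g+1+j$, the coefficient of
$s^l$ in $\Psi\cdot\Delta_j(\theta)\Phi$ is zero.
\end{lemma}

\begin{proof}
Put $d=g+1+j$ and $i=d-l$, so that $g<d\le m$ and $0\le i<d-\tau$. The
coefficient of $h^l(-\eta)^i$ in $\Gamma_d$ is
\[ \sum_{a+b=l}\binom{k-a}{i}w_at_b
=\frac1{i!}\sum_{a+b=l}(k-a)!\,w_a\,\frac{t_b}{(\sigma-1-j+b)!}. \]
It vanishes by lemma \ref{lemmavan}. It remains to notice that
$1/(\sigma-1-j+b)!=\Delta_j(b)/(\sigma-1+b)!$.
\end{proof}

\section{The $2$-adic estimate}\label{secadic}

The method of this section is Atiyah's use of $\gamma$-operations for
nonimmersion theorems \cite{At}. For manifolds with quadratic entry locus, a
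related divisibility by powers of $2$ was found by Russo \cite{Ru} in a
different way.

\subsection{The divisibility}
By (a) and (\ref{range}), the linear inclusion of $\PP^{m+1}$ in $\PP^N$ is
homotopic to a continuous map into $X$. Pull $E$ back by this map. The
topological $K$-ring of $\PP^{m+1}$ is generated by the hyperplane bundle. So
there is a Laurent polynomial $\mathcal E(L)\in\ZZ[L^{\pm1}]$ with
\begin{equation}\label{Kclass}
\ch E=\mathcal E(e^H)\quad\text{in degrees at most } m+1 .
\end{equation}
Write $(\mathcal E(L)-c)/(1-L^{-1})=\sum_in_iL^i$ with $n_i\in\ZZ$. By
(\ref{chW}), $\ch W=\sum n_ie^{ih}$ in degrees at most $m$. In particular
$\sum n_i=k$.

\begin{lemma}\label{lemmadiv} {\bf Divisibility Lemma}

For $1\le l\le\sigma-1$,
\[ v_2\binom kl\ge l+1-\lceil\sigma/2\rceil . \]
\end{lemma}

\begin{proof}
Consider the homomorphism from the ring of symmetric power series over $\QQ$ in
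variables $z_1,z_2,\dots$ to $\QQ[h]/(h^{m+1})$ which sends the $a$-th power
sum to
\[ \sum_in_i\bigl(i^a+(i-1)^a\bigr)h^a . \]
For $d\le m$ it sends the $d$-th elementary symmetric function to
$c_d(W\oplus W(-1))$. By lemma \ref{lemmavan} with $\eta=0$, it therefore kills
all elementary symmetric functions of degree greater than $g$.

Let $d>g$. The $d$-th elementary symmetric function of
$e^{z_1}-1,e^{z_2}-1,\dots$ vanishes when at most $g$ variables are nonzero.
So each of its homogeneous components lies in the ideal generated by the
elementary symmetric functions of degree greater than $g$, and it is killed
too. Its image is the value at $L=e^h$ of the coefficient
$\gamma^d(L)\in\ZZ[L^{\pm1}]$ of $T^d$ in
\[ \prod_i\Bigl(\bigl(1+(L^i-1)T\bigr)\bigl(1+(L^{i-1}-1)T\bigr)\Bigr)^{n_i}. \]
Hence $\gamma^d(L)$ is divisible by $(1-L)^{m+1}$ in $\ZZ[L^{\pm1}]$.

At $L=-1$ the product equals $(1-2T)^k$. So $2^{m+1}$ divides $2^d\binom kd$.
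Now take $d=k-l$.
\end{proof}

\subsection{The lower bound for $k$}

\begin{lemma}\label{lemmalow}
If $\sigma=4$, then $k\ge8$. If $\sigma=5$, then $k\ge16$. If $\sigma\ge6$ and
$(k,\sigma)\ne(16,8)$, then
\begin{equation}\label{low}
k\ge\sigma+\lfloor\sigma^2/4\rfloor-3 .
\end{equation}
\end{lemma}

\begin{proof}
By Kummer's theorem on carries, $v_2\binom kl+v_2(l)\le\log_2k$. Lemma
\ref{lemmadiv} with $l=\sigma-1$ therefore gives $k\ge2^{\lceil\sigma/2\rceil}$.
For $\sigma=5,6$, the choice $l=4$ gives $k\ge16$.

For $\sigma=6,7,8,9,10$ the right side of (\ref{low}) is $12,16,21,26,32$. For
$\sigma\ge9$ it less than doubles when $\sigma$ increases by $2$. This settles
all cases except $\sigma=4$ and $\sigma=8$.

For $\sigma=4$ we know $k\ge5$, $4\mid\binom k3$ and $2\mid\binom k2$. The
values $\binom53=10$, $\binom62=15$, $\binom73=35$ exclude $k=5,6,7$.

For $\sigma=8$ we know $k\ge16$ and $v_2\binom kl\ge l-3$ for $l\le7$. The
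values
\[ \tbinom{17}7=8\cdot2431,\quad\tbinom{18}6=4\cdot4641,\quad
\tbinom{19}7=4\cdot12597,\quad\tbinom{20}4=4845 \]
exclude $k=17,18,19,20$.
\end{proof}

\begin{lemma}\label{lemmaexc}
If theorem \ref{thmmain} holds for coindex $8$, then $(k,\sigma)\ne(16,8)$.
\end{lemma}

\begin{proof}
Otherwise $c=24$, $n\ge50$ and $m=12$. A general vector of $\CC^{N+1}$ defines
a section of $E$ whose zero locus is smooth of codimension $24$. It is nonempty
because $\Tan X=\PP^N$. Let $\Sigma$ be a connected component. Then
$-K_\Sigma=\cO_\Sigma(r-16)$, so $\Sigma$ has coindex $8$ and dimension at
least $26=3\cdot8+2$.

By assumption $\Sigma\subset\PP^N$ is a complete intersection, of degrees
$d_1,\dots,d_{48}\ge1$ with $\sum(d_i-1)=8$. Its normal bundle is an extension
of $E(1)|_\Sigma$ by $E|_\Sigma$. By (\ref{Kclass}),
\[ (1+L^{-1})\mathcal E(L)\equiv\sum_iL^{d_i-1}\pmod{(1-L)^{14}} . \]
Putting $L=-1$, we find that $2^{14}$ divides $\sum_i(-1)^{d_i-1}$. But this
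sum lies between $32$ and $48$.
\end{proof}

\section{The two differential equations}\label{secode}

\subsection{The resultant}
Put $x_v=\sigma+v-1$ and $y_v=k-v+1$. By (\ref{twist}), the $l$-th coefficient
of $e^{-s}\Psi$ is that of $\Phi$ multiplied by $\prod_{v=1}^lx_v/y_v$. The next
lemma limits how long such a relation can persist between solutions of first
order equations. The degree of a rational function is the number of its poles
on $\PP^1$, counted with multiplicity.

\begin{lemma}\label{lemmares} {\bf Resultant Lemma}

Let $f=\sum f_ls^l$ and $f^\sharp=\sum f^\sharp_ls^l$ be power series with
constant term $1$. Suppose that $\theta f/f$ and $\theta f^\sharp/f^\sharp$ are
rational functions of degrees $D$ and $D'$, that at least one of them has a
pole at $\infty$, and that $D'<\sigma$. Let $0\le M\le k$, and suppose that
\[ f_l^\sharp=f_l\prod_{v=1}^l\frac{x_v}{y_v}\qquad\text{for }0\le l\le M. \]
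Then $M<DD'+D+D'$.
\end{lemma}

\begin{proof}
Set $f_l=f^\sharp_l=0$ for $l<0$. Clearing denominators in the differential
equations, we get recurrences, valid for all $l\in\ZZ$,
\[ \mathrm I_l:\ \sum_{i=0}^D\alpha_i(l)f_{l-i}=0,\qquad\text{and}\qquad
\sum_{i=0}^{D'}\beta_i(l)f^\sharp_{l-i}=0 . \]
Here $\alpha_i,\beta_i$ are polynomials of degree at most one, and
$\alpha_0(l)=\beta_0(l)=l$. If $\theta f/f$ has a pole at $\infty$, then
$\alpha_D$ is a nonzero constant. If $\theta f^\sharp/f^\sharp$ has one, then
$\beta_{D'}$ is a nonzero constant. For all integers $l\le M$ the second
recurrence gives
\[ \mathrm J_l:\ \sum_{i=0}^{D'}\beta_i(l)
\Bigl(\prod_{v=l-i+1}^{l}y_v\Bigr)
\Bigl(\prod_{v=l-D'+1}^{l-i}x_v\Bigr)f_{l-i}=0 . \]

Regard $\mathrm I_l,\dots,\mathrm I_{l-D'+1}$ and
$\mathrm J_l,\dots,\mathrm J_{l-D+1}$ as a square linear system in the unknowns
$f_l,\dots,f_{l-D-D'+1}$. Its determinant $\delta(l)$ is a polynomial in $l$ of
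degree at most $D'+D(D'+1)$.

For $0\le l\le M$ our coefficients solve the system, and they are not all zero.
Indeed, otherwise the corresponding coefficients of $f^\sharp$ would vanish as
well. A recurrence whose last coefficient is a nonzero constant can be run
downwards, and it would give $f_0=0$ or $f_0^\sharp=0$. So $\delta$ has at least
$M+1$ zeros, and it suffices to show that $\delta\ne0$.

Suppose that $\alpha_D$ is a nonzero constant, and evaluate at $l=k+D$. Since
$y_{k+1}=0$, the rows $\mathrm J_{k+1},\dots,\mathrm J_{k+D}$ involve only the
unknowns of indices $k+1,\dots,k+D$. On these they form a triangular block. Its
diagonal entries are $j\prod_{v=j-D'+1}^jx_v$ with $k<j\le k+D$, and they are
positive. On the other $D'$ unknowns the rows $\mathrm I$ form a triangular
block with diagonal entries $\alpha_D$. Hence $\delta(k+D)\ne0$.

Suppose that $\beta_{D'}$ is a nonzero constant, and evaluate at
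$l=D'-\sigma<0$. Since $x_{1-\sigma}=0$, the rows $\mathrm J$ involve only the
$D$ unknowns of index at most $-\sigma$. On these they form a triangular block,
whose diagonal entries are $\beta_{D'}$ times products of positive numbers
$y_v$. On the other unknowns the rows $\mathrm I$ form a triangular block with
the negative diagonal entries $1-\sigma,\dots,D'-\sigma$. Hence
$\delta(D'-\sigma)\ne0$.
\end{proof}

\subsection{The bound on the codimension}

\begin{theorem}\label{thmcodim}
If $\sigma>0$, then $(k,\sigma)=(16,8)$.
\end{theorem}

\begin{proof}
Suppose not. Then $\sigma\ge4$ by lemma \ref{lemmafour}, and the bounds of lemma
\ref{lemmalow} hold. By lemma \ref{lemmapoly} with $j=0,1$, there are
polynomials $A_0,A_1$ of degree at most $\tau$, with $A_0(0)=1$ and $A_1(0)=0$,
such that
\[ \Psi\Phi\equiv A_0,\qquad\Psi\,\theta\Phi\equiv A_1\pmod{s^{g+2}} . \]
Define power series with constant term $1$ by
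\[ \frac{\theta f}{f}=R:=\frac{A_1}{A_0},\qquad\tilde f:=\frac{A_0}{f},\qquad
f^\sharp:=e^{-s}\tilde f . \]
Then
\begin{equation}\label{approx}
f\equiv\Phi,\qquad\tilde f\equiv\Psi\pmod{s^{g+2}} .
\end{equation}
Put $\tilde R:=\theta\tilde f/\tilde f=\theta A_0/A_0-R$. Both $R$ and
$\tilde R$ have degree at most $\tau$, and
$\theta f^\sharp/f^\sharp=\tilde R-s$. Thus, in the notation of lemma
\ref{lemmares},
\[ D=\deg R\le\tau,\qquad D'\le\deg\tilde R+1\le\tau+1<\sigma . \]
The sum of $\theta f/f$ and $\theta f^\sharp/f^\sharp$ is $\theta A_0/A_0-s$, so
one of them has a pole at $\infty$. By (\ref{twist}) and (\ref{approx}), lemma
\ref{lemmares} applies with $M=g+1$.

For $\sigma=4$ it gives $k-3<5$, and for $\sigma=5$ it gives $k-4<11$. Both
contradict lemma \ref{lemmalow}.

Let $\sigma\ge6$. Lemma \ref{lemmapoly} now holds for $j=2$ as well. So
$\Psi\,\theta^2\Phi\equiv A_2$ modulo $s^{g+2}$ for a polynomial $A_2$ of degree
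at most $\tau$. We draw three conclusions.

\smallskip

{\it 1) The equality $\theta R+R^2=A_2/A_0$ holds exactly.}

The left side is $\theta^2f/f$. By (\ref{approx}), the polynomial
\[ A_0\,\theta A_1-A_1\,\theta A_0+A_1^2-A_0A_2 \]
is divisible by $s^{g+2}$. Its degree is at most $2\tau$. Inequality
(\ref{low}) implies $k\ge3\sigma-7$, that is, $2\tau\le g+1$. So the polynomial
is zero.

\smallskip

{\it 2) The congruences (\ref{approx}) hold modulo $s^{g+3}$.}

Put $l=g+2$, and let $a$ and $b$ be the coefficients of $s^l$ in
$\Psi-\tilde f$ and $\Phi-f$. For $j=1,2$, the series
$\tilde f\cdot\Delta_j(\theta)f$ is a polynomial of degree at most $\tau<l$, by
1). The coefficient of $s^l$ in $\Psi\cdot\Delta_j(\theta)\Phi$ vanishes too, by
lemma \ref{lemmapoly}. Hence
\[ a\,\Delta_j(0)+b\,\Delta_j(l)=0\qquad(j=1,2). \]
The determinant of this system is $(\sigma-1)(\sigma-1+l)l\ne0$. So $a=b=0$.

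\smallskip

{\it 3) We have $\deg R+\deg\tilde R\le\tau$.}

Neither function has a pole at $0$. At another point $s_0\in\PP^1$, let $o$ and
$\tilde o$ be their pole orders. Let $\mu$ be the order of vanishing of $A_0$
at $s_0$, with $\mu=\tau-\deg A_0$ if $s_0=\infty$. The numbers $\mu$ add up to
$\tau$, so it suffices to show $o+\tilde o\le\mu$. Each of $R$, $\tilde R$ and
$\theta R+R^2$ has a pole of order at most $\mu$. The sum
$R+\tilde R=\theta A_0/A_0$ has only simple poles, and none at $\infty$.

If $o=0$, there is nothing more to prove. If $o\ge2$, or if $o=1$ and
$s_0=\infty$, then $\tilde o=o$ and $\theta R+R^2$ has a pole of order $2o$. So
$2o\le\mu$. Finally let $o=1$ and $s_0\neq\infty$. Then $\tilde o\le1$, and we
may assume $\mu=1$. If $\kappa\ne0$ is the residue of $R\,ds/s$ at $s_0$, the
coefficient of $(s-s_0)^{-2}$ in $\theta R+R^2$ is $s_0^2\kappa(\kappa-1)$.
Hence $\kappa=1$. The poles of $R$ and $\theta A_0/A_0$ then cancel in
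$\tilde R$, and $\tilde o=0$.

\smallskip

By 2), lemma \ref{lemmares} applies with $M=g+2$. By 3),
$(D+1)+(D'+1)\le\tau+3=\sigma$. Therefore
\[ k-\sigma+2<(D+1)(D'+1)-1\le\lfloor\sigma^2/4\rfloor-1 . \]
This contradicts (\ref{low}).
\end{proof}

\subsection{Proof of main theorem \ref{thmmain}}
As explained in section \ref{setup}, we may assume that $k\ge1$ and
$\Tan X=\PP^N$. If $k\ne16$, theorem \ref{thmcodim} gives $c\le k$, and $X$ is a
complete intersection by theorem \ref{thmsplit}. In particular theorem
\ref{thmmain} holds for $k=8$. By lemma \ref{lemmaexc} and theorem
\ref{thmcodim}, we then have $c\le k$ also for $k=16$, and theorem
\ref{thmsplit} applies again. \qed

\subsection{Proof of corollary \ref{corhcl}}
Put $a=\dim F$. We use the results of Beltrametti--Sommese--Wi\'sniewski,
Wi\'sniewski and Hwang collected in \cite[Theorem 2.2]{IR}. Since
$a\ge(n-1)/2$, there is a Mori contraction of the given lines. Its general
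fiber $Y$ has $-K_Y=\cO_Y(a+2)$, the variety $F$ is the variety of lines of $Y$
through a general point $x$, and $F$ spans $\PP(T_xY)$.

The hypothesis $a>2(\dim Y-1-a)$ is equivalent to $a+2\ge(2\dim Y+5)/3$. By
theorem \ref{thmmain}, $Y$ is a complete intersection, say of degrees $d_j$.
The scheme $F\subset\PP(T_xY)$ is defined by the homogeneous parts of degrees
$2,\dots,d_j$ of the equations of $Y$ at $x$. Their number is
$\sum(d_j-1)=\dim Y-1-a$, the codimension of $F$. \qed

\section{The extremal examples}\label{examples}

\subsection{The spinor tenfold}
The spinor variety $S\subset\PP^{15}$ has $n=10$ and $r=8$, so $3r=2n+4$. It is
not a complete intersection, since $b_6(S)=2$. Here $k=3$ and $c=5$. The
variety of lines is $Gr(2,5)\subset\PP^9$, of dimension $p=2k$. The singular
loci of the quadrics in $A$ are linear spaces $\PP^3$ which cover it. They have
dimension exactly $p/2$, so $S$ lies on the boundary of the argument of lemma
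\ref{lemmafour}.

\subsection{The Cayley plane}
The Cayley plane in $\PP^{26}$ has $n=16$ and $r=12$, so again $3r=2n+4$. It is
not a complete intersection, since $b_8=2$. After projection to $\PP^{25}$ we
have $k=5$, $c=9$, $\sigma=4$ and $g=1$. The variety of lines is $S$, and the
total Chern classes of $W$ and $W(-1)$ are
\[ 1+3h+4h^2+\cdots\qquad\text{and}\qquad1-2h+2h^2+\cdots . \]
Thus $c_2(W\oplus W(-1))=0$, as in lemma \ref{lemmavan}. Since $n-c=7$, the
argument of lemma \ref{lemmadiv} runs with $m=2$, and it says that $2^3$ divides
$2^2\binom52=40$. One more dimension would give $m=3$, and $2^4$ does not divide
$40$. So the Cayley plane lies on the boundary of the $2$-adic estimate.

\begin{thebibliography}{99}

\bibitem{AC} C. Araujo and A.-M. Castravet,
{\it Polarized minimal families of rational curves and higher Fano manifolds},
Amer. J. Math. {\bf 134} (2012), 87--107.

\bibitem{At} M. Atiyah, {\it Immersions and embeddings of manifolds},
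Topology {\bf 1} (1962), 125--132.

\bibitem{BC} E. Ballico and L. Chiantini,
{\it On smooth subcanonical varieties of codimension $2$ in $\PP^n$, $n\ge4$},
Ann. Mat. Pura Appl. {\bf 135} (1983), 99--117.

\bibitem{Ba} W. Barth,
{\it Transplanting cohomology classes in complex-projective space},
Amer. J. Math. {\bf 92} (1970), 951--967.

\bibitem{BV} W. Barth and A. Van de Ven,
{\it A decomposability criterion for algebraic $2$-bundles on projective
spaces}, Invent. Math. {\bf 25} (1974), 91--106.

\bibitem{Fa} G. Faltings,
{\it Ein Kriterium f\"ur vollst\"andige Durchschnitte},
Invent. Math. {\bf 62} (1981), 393--401.

\bibitem{Fe} T. Fedorov,
{\it On projective varieties of degree less than their dimension},
Preprint 2026, arXiv:2612.15357.

\bibitem{Fu} T. Fujita, {\it Classification theories of polarized varieties},
London Math. Soc. Lecture Note Ser. {\bf 155}, Cambridge Univ. Press, 1990.

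\bibitem{FH} W. Fulton and J. Hansen,
{\it A connectedness theorem for projective varieties, with applications to
intersections and singularities of mappings},
Ann. of Math. {\bf 110} (1979), 159--166.

\bibitem{Gi} A. Givental, {\it Equivariant Gromov-Witten invariants},
IMRN 1996, No. 13, 613--663.

\bibitem{Ha} R. Hartshorne,
{\it Varieties of small codimension in projective space},
Bull. Amer. Math. Soc. {\bf 80} (1974), 1017--1032.

\bibitem{HM} H. Hironaka and H. Matsumura,
{\it Formal functions and formal embeddings},
J. Math. Soc. Japan {\bf 20} (1968), 52--82.

\bibitem{Hw} J.-M. Hwang,
{\it Geometry of minimal rational curves on Fano manifolds},
ICTP Lect. Notes {\bf 6} (2001), 335--393.

\bibitem{IR} P. Ionescu and F. Russo,
{\it Manifolds covered by lines and the Hartshorne Conjecture for quadratic
manifolds}, Amer. J. Math. {\bf 135} (2013), 349--360, arXiv:1209.2047.

\bibitem{Ki} B. Kim,
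{\it Quantum hyperplane section theorem for homogeneous spaces},
Acta Math. {\bf 183} (1999), 71--99.

\bibitem{KO} S. Kobayashi and T. Ochiai,
{\it Characterizations of complex projective spaces and hyperquadrics},
J. Math. Kyoto Univ. {\bf 13} (1973), 31--47.

\bibitem{Lan} J. M. Landsberg,
{\it On second fundamental forms of projective varieties},
Invent. Math. {\bf 117} (1994), 303--315.

\bibitem{La} M. Larsen, {\it On the topology of complex projective manifolds},
Invent. Math. {\bf 19} (1973), 251--260.

\bibitem{LLY} B. Lian, K. Liu and S.-T. Yau, {\it Mirror principle I},
Asian J. Math. {\bf 1} (1997), 729--763.

\bibitem{Ma} L. Manivel, {\it Vanishing theorems for ample vector bundles},
Invent. Math. {\bf 127} (1997), 401--416.

\bibitem{Mo} S. Mori, {\it Projective manifolds with ample tangent bundles},
Ann. of Math. {\bf 110} (1979), 593--606.

\bibitem{Mu} S. Mukai,
{\it Biregular classification of Fano $3$-folds and Fano manifolds of coindex
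$3$}, Proc. Nat. Acad. Sci. U.S.A. {\bf 86} (1989), 3000--3002.

\bibitem{Ru} F. Russo, {\it Varieties with quadratic entry locus, I},
Math. Ann. {\bf 344} (2009), 597--617.

\bibitem{Sa} E. Sato,
{\it Projective manifolds swept out by large-dimensional linear spaces},
Tohoku Math. J. {\bf 49} (1997), 299--321.

\bibitem{Wi} J. Wi\'sniewski, {\it On a conjecture of Mukai},
Manuscripta Math. {\bf 68} (1990), 135--141.

\bibitem{Za} F. Zak, {\it Tangents and secants of algebraic varieties},
Transl. Math. Monographs {\bf 127}, Amer. Math. Soc., 1993.

\end{thebibliography}
\end{document}
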